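\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\blacksquare$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Metastability and propagation of chaos for planar many-boson systems with a point pair-interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ particles in the plane with the renormalized delta interaction of small scattering length $a$. The spectrum of this Hamiltonian extends below $-a^{-2}$. We prove that nevertheless, on states of finite kinetic energy and variance, its dynamics agrees in norm and for all times with that of hard discs of diameter $a$, up to an error $CN^Ca^\delta$. A similar bound holds for every repulsive short-range potential with the same scattering length. For $a=e^{-4\pi N/g}$ we deduce propagation of chaos, uniformly in time and with a polynomial rate. This derives the defocusing cubic NLS equation in two dimensions from an exact point interaction. The missing energy estimate is replaced by an a priori bound, independent of $a$, which comes from the scale anomaly.
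\end{abstract}

\section{Introduction}

This paper is about the conservation of chaos in a planar Bose gas whose particles interact only on contact. In two dimensions the coupling constant of a delta potential has to be renormalized, and what remains of it is a length $a>0$. The resulting Hamiltonian $H_a$ acts as $\sum_{i=1}^N-\Delta_{x_i}$ away from collisions, and the functions in its domain behave as
\begin{equation}\label{bc}
\Psi(x_1,\dots,x_N)\sim c_{ij}\,\log\frac{|x_i-x_j|}{a}\qquad\text{when } x_i-x_j\to0,
\end{equation}
where $c_{ij}$ depends on the remaining variables. This operator was constructed by Dell'Antonio, Figari and Teta \cite{DFT}; see also \cite{DR,GH,GQT}.

On waves of unit wavelength, a small scattering length acts like the potential $4\pi\delta(x)/\log(1/a)$. The mean field scaling is therefore
\begin{equation}\label{scaling}
a=a_N=e^{-4\pi N/g},\qquad g>0,
\end{equation}
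and the expected limit is the defocusing equation
\begin{equation}\label{nls}
i\partial_t\varphi=-\Delta\varphi+g|\varphi|^2\varphi,\qquad \varphi_{|t=0}=\varphi_0,\qquad x\in\R^2 .
\end{equation}
Let $\gamma^t_{k,N}$ be the $k$-particle reduced density matrix of $e^{-itH_{a_N}}\varphi_0^{\otimes N}$. Chaos is conserved if
\begin{equation}\label{chaos}
\lim_{N\to\infty}{\rm Tr}\,\big|\gamma^t_{k,N}-|\varphi_t^{\otimes k}\ra\la\varphi_t^{\otimes k}|\big|=0\qquad\text{for every }k.
\end{equation}

In one dimension the delta potential is form bounded. The corresponding problem was studied through the BBGKY hierarchy in \cite{ABGT,AGT}. It was solved by Ammari and Breteaux \cite{AB}, whose paper is our starting point, with the coherent state method of \cite{Hep,GiVe1,RoSch}. Rosenzweig \cite{Ros} later obtained a rate of convergence. In the plane, the derivations of \eqref{nls} that we know of start from a regular potential of shrinking range. The first is due to Kirkpatrick, Schlein and Staffilani \cite{KSS}. Jeblick, Leopold and Pickl \cite{JLP} treated bounded nonnegative potentials up to the exponential Gross--Pitaevskii scaling. Norm approximations, which also allow attraction, are proved in \cite{NN,BDN} for polynomial scalings, and by Reichmann \cite{Rei} for ranges down to $e^{-N^\kappa}$ with $\kappa<1/4$. These works control the kinetic energy by a lower bound on the Hamiltonian, or on its restriction to states with few excitations.

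No useful bound of this kind holds for $H_{a_N}$, because a planar point interaction always binds. Two particles form a dimer of energy $-8e^{-2\gamma_E}a^{-2}$, where $\gamma_E$ is Euler's constant. The $N$-body ground state is deeper by a factor exponential in $N$ (Frank and Seiringer \cite{FS}; see also \cite{LW}). The repulsive gas described by \eqref{nls} can thus only be metastable. Three of its particles may turn into a dimer and a fast atom without violating any conservation law, and one has to prove that this is unlikely.

\bigskip

Our main purpose is to establish this metastability, in a form that is not tied to the mean field regime. Let $V\geq0$ be any radial potential of range $\ell\le1$ and scattering length $a$, hard cores included, and let $H^V$ be the associated $N$-body Hamiltonian. Theorem \ref{main} states that, with absolute constants $C,\delta>0$,
\begin{equation}\label{intro-main}
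\sup_{t\in\R}\big\|e^{-itH_a}\Psi-e^{-itH^V}\Psi\big\|\le CN^C\ell^{\delta}\Big(\|\Psi\|+\||x|\Psi\|+\la\Psi,H^V\Psi\ra^{1/2}\Big).
\end{equation}
Neither condensation nor symmetry is assumed. For hard discs $\ell=a$, so the error is exponentially small in the scaling \eqref{scaling}, and it stays small when $N$ is as large as a power of $1/a$. In particular the gas almost never forms bound clusters (Corollary \ref{norecomb}). From \eqref{intro-main} we deduce \eqref{chaos} for every $g>0$ and every Schwartz datum, with a rate $N^{-c}$ that is uniform in $t\in\R$ (Theorem \ref{thm-chaos}). We know of no earlier derivation of the defocusing equation from $H_a$. We have not tried to optimize the exponents.

The main tool is Proposition \ref{virial}. A dilation maps $H_a$ to a point Hamiltonian with another scattering length, and Green's formula expresses the discrepancy through the coefficients $c_{ij}$ in \eqref{bc}. In infinitesimal form this is the relation between scale anomaly and contact that is familiar in physics \cite{OPL,Hof,DDLO}. We integrate the exact relation over the dilation group, in the spirit of the commutator estimates of Lavine \cite{Lav} and Soffer \cite{Sof}. The outcome is that a localized state with moderate $\|H_a\Psi\|$ has little mass near the collisions, whatever the value of $a$.

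\bigskip

Notation is fixed in Section \ref{s-prelim}. Sections \ref{s-system} and \ref{s-nls} introduce the quantum and the classical dynamics. The a priori bound is proved in Section \ref{s-anomaly}, the comparison \eqref{intro-main} in Section \ref{s-compare}, and propagation of chaos in Section \ref{s-chaos}. Two appendices contain auxiliary estimates.

\section{Preliminaries}\label{s-prelim}

Let $N\ge2$, $x=(x_1,\dots,x_N)\in\R^{2N}$, and let $H_0=-\Delta$ on $L^2(\R^{2N})$. Permutation symmetry plays no role before Section \ref{s-chaos}. For a pair $\sigma=\{i,j\}$ with $i<j$ we set
\[
y_\sigma=\frac{x_i-x_j}{\sqrt2}\in\R^2,\qquad \pi_\sigma=\{y_\sigma=0\},
\]
and we let $z_\sigma\in\R^{2N-2}$ be orthonormal coordinates on $\pi_\sigma$. Then $H_0=-\Delta_{y_\sigma}-\Delta_{z_\sigma}$. The trace on $\pi_\sigma$ is denoted by $\tau_\sigma$, and $\tau=(\tau_\sigma)_\sigma$. For $\sigma\ne\nu$ the subspace $\pi_\sigma\cap\pi_\nu$ has codimension four, and the distance $r_{\sigma\nu}$ to it satisfies
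\begin{equation}\label{geom}
|y_\sigma|\le r_{\sigma\nu}\le2\max(|y_\sigma|,|y_\nu|).
\end{equation}
Indeed, the normal planes of $\pi_\sigma$ and $\pi_\nu$ make an angle $\pi/2$ or $\pi/3$.

We write $\|\cdot\|$ for $L^2$ norms, $\|\Psi\|_{H^s}=\|(1-\Delta)^{s/2}\Psi\|$, and $\|\Psi\|_K=\|K\Psi\|+\|\Psi\|$ for the graph norm of a self-adjoint operator $K$. Outside Sections \ref{s-nls} and \ref{s-chaos}, the letter $C$ stands for absolute constants, and
\[
X\lesssim Y\qquad\text{means}\qquad X\le CN^C\,Y .
\]
We fix a smooth nonincreasing function $\theta$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$.

In Section \ref{s-chaos} we use the symmetric Fock space over $L^2(\R^2)$, with vacuum $\Omega$, creation and annihilation operators $b^*_x,b_x$, second quantization $d\Gamma$, and number operator $\N$. The Weyl operator $W(f)=e^{b^*(f)-b(f)}$ satisfies $W(f)^*b_xW(f)=b_x+f(x)$. If $\|\varphi\|=1$, the $N$-particle component of $W(\sqrt N\varphi)\Omega$ is
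\begin{equation}\label{dN}
d_N\,\varphi^{\otimes N},\qquad d_N^2=\frac{e^{-N}N^N}{N!}\ge\frac1{e\sqrt N}.
\end{equation}

\section{Many-boson systems}\label{s-system}

We first recall the construction of the point Hamiltonian \cite{DFT,DR,GQT}. Let $a>0$ and $\fa=a/\sqrt2$. For $\lambda>0$ put $G^\lambda_\sigma=(H_0+\lambda)^{-1}\tau_\sigma^*$, a bounded operator from $L^2(\pi_\sigma)$ to $L^2(\R^{2N})$. With $\omega_\lambda=(\lambda-\Delta_{z_\sigma})^{1/2}$ and the Bessel function $K_0$,
\[
(G_\sigma^\lambda\xi)(y,\cdot)=\frac1{2\pi}K_0(|y|\omega_\lambda)\,\xi .
\]
Since $|K_0(r)+\log(r/2)+\gamma_E|\le Cr$, we have for $\xi\in H^2$, in $L^2(\pi_\sigma)$,
\begin{equation}\label{asym}
\lim_{y\to0}\Big[(G^\lambda_\sigma\xi)(y,\cdot)+\frac1{2\pi}\log\frac{|y|}{\fa}\;\xi\Big]=-L^\lambda_a\xi,\qquad L_a^\lambda:=\frac1{2\pi}\Big(\log\frac{\fa\,\omega_\lambda}2+\gamma_E\Big).
\end{equation}

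Let $\nu\ne\sigma$ and $\xi\in H^2$. The function $G^\lambda_\sigma\xi$ has two $L^2$ derivatives in the variable $x_k$, $k\in\nu\setminus\sigma$, so it has a trace on $\pi_\nu$. The operator $\tau_\nu G_\sigma^\lambda$ is bounded on $L^2$ uniformly in $\lambda$, and its adjoint is $\tau_\sigma G^\lambda_\nu$. To see this, pass to Fourier variables and freeze the momentum along $\pi_\sigma\cap\pi_\nu$. The kernel is then dominated by $C(|p|^2+|p'|^2)^{-1}$ on $\R^2\times\R^2$, and Schur's test applies with the weight $|p|^{-1}$.

For $\xi=(\xi_\sigma)\in\bigoplus_\sigma L^2(\pi_\sigma)$ we set
\[
G^\lambda\xi=\sum_\sigma G_\sigma^\lambda\xi_\sigma,\qquad(\Gamma_a^\lambda\xi)_\sigma=L_a^\lambda\xi_\sigma-\sum_{\nu\ne\sigma}\tau_\sigma G_\nu^\lambda\xi_\nu .
\]
The operator $\Gamma^\lambda_a$ is self-adjoint on the domain of its diagonal part, which depends neither on $a$ nor on $\lambda$.

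\begin{defn}\label{def-H}
The domain $\D(H_a)$ consists of the functions $\Theta=\Phi+G^\lambda\xi$ with $\Phi\in H^2(\R^{2N})$, $\xi\in\D(\Gamma_a^\lambda)$ and $\tau\Phi=\Gamma^\lambda_a\xi$. On it,
\[
(H_a+\lambda)\Theta=(H_0+\lambda)\Phi .
\]
We call $\xi$ the charge of $\Theta$.
\end{defn}
As distributions, $H_0\Theta=H_a\Theta+\sum_\sigma\xi_\sigma\,\delta(y_\sigma)$. Hence $\Theta$ determines its charge.

\begin{prop}\label{green}
The operator $H_a$ does not depend on $\lambda$ and is self-adjoint. If $\Theta\in\D(H_a)$ and $\Theta'\in\D(H_{a'})$ have charges $\xi$ and $\xi'$, then
\begin{equation}\label{eq-green}
\la H_a\Theta,\Theta'\ra-\la\Theta,H_{a'}\Theta'\ra=\frac1{2\pi}\log\frac a{a'}\;\la\xi,\xi'\ra .
\end{equation}
\end{prop}
\pf By the resolvent identity $G^\lambda-G^{\lambda'}$ maps into $H^2$, and \eqref{asym} gives $\tau(G^\lambda-G^{\lambda'})=\Gamma_a^{\lambda'}-\Gamma_a^\lambda$. This proves the independence of $\lambda$. Next,
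\[
\la(H_a+\lambda)\Theta,\Theta'\ra=\la(H_0+\lambda)\Phi,\Phi'\ra+\la\tau\Phi,\xi'\ra=\la(H_0+\lambda)\Phi,\Phi'\ra+\la\Gamma_a^\lambda\xi,\xi'\ra .
\]
Subtract the analogous expression for $\la\Theta,(H_{a'}+\lambda)\Theta'\ra$ and use $\Gamma_a^\lambda-\Gamma_{a'}^\lambda=(2\pi)^{-1}\log(a/a')$. This gives \eqref{eq-green}, so $H_a$ is symmetric. For large $\lambda$ we have $\Gamma_a^\lambda\ge1$. Then $H_a+\lambda$ is onto, and $H_a$ is self-adjoint.\cqfd

For large $\lambda$ the resolvent is $(H_0+\lambda)^{-1}+G^\lambda(\Gamma_a^\lambda)^{-1}(G^\lambda)^*$, which is the formula of \cite{DR,GQT}. The operator $H_a$ commutes with permutations and with complex conjugation.

\begin{lem}\label{domain}
(i) If $\Theta\in H^2$ vanishes near every $\pi_\sigma$, then $\Theta\in\D(H_a)$ and $H_a\Theta=H_0\Theta$.\\
(ii) Let $c\in H^2(\pi_\sigma)$, and let $\vartheta\in C_c^\infty(\R^2)$ equal $1$ near the origin. Suppose that $\Theta=\vartheta(y_\sigma)\log(|y_\sigma|/\fa)\,c(z_\sigma)$ vanishes near $\pi_\nu$ for all $\nu\ne\sigma$. Then $\Theta\in\D(H_a)$, and $H_a\Theta$ is the function $-\Delta\Theta$ computed outside $\pi_\sigma$.
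\end{lem}
\pf In (i) take $\xi=0$. In (ii) take $\xi_\sigma=-2\pi c$ and $\xi_\nu=0$ for $\nu\neq\sigma$, and put $\Phi=\Theta-G^\lambda\xi$. Since $-\Delta\log|y|=-2\pi\delta$, the distribution $(H_0+\lambda)\Phi$ is the $L^2$ function $(-\Delta+\lambda)\Theta$ computed outside $\pi_\sigma$. Thus $\Phi\in H^2$. By \eqref{asym}, $\tau_\sigma\Phi=L_a^\lambda\xi_\sigma$. For $\nu\ne\sigma$ we have $\tau_\nu\Theta=0$, that is, $\tau_\nu\Phi=-\tau_\nu G_\sigma^\lambda\xi_\sigma$. Hence $\tau\Phi=\Gamma_a^\lambda\xi$.\cqfd

We now describe the repulsive systems that serve for comparison.

\begin{defn}
A radial function $V:\R^2\to[0,\infty]$ is admissible with range $\ell\in(0,1]$ if it vanishes for $|x|>\ell$, is not zero almost everywhere, and for some $r_0\ge0$ is infinite on $\{|x|<r_0\}$ and integrable on $\{|x|>r_0\}$.
\end{defn}
The closed form
\[
\fq_V(\Psi)=\|\nabla\Psi\|^2+\sum_{i<j}\int V(x_i-x_j)|\Psi|^2\,dx
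\]
defines a self-adjoint operator $H^V\ge0$ on the subspace of $L^2(\R^{2N})$ of functions supported where all $|x_i-x_j|\ge r_0$. We measure initial data by
\[
M_V(\Psi)=\|\Psi\|+\||x|\Psi\|+\fq_V(\Psi)^{1/2}.
\]
Three standard facts will be used. First, if $\chi$ is smooth and bounded together with its first two derivatives, then $\chi\,\D(H^V)\subset\D(H^V)$ and
\begin{equation}\label{leibniz}
H^V(\chi\Psi)=\chi H^V\Psi-2\nabla\chi\cdot\nabla\Psi-(\Delta\chi)\Psi .
\end{equation}
Second, a function that vanishes on all the tubes $\{|y_\sigma|<2\ell\}$ lies in $\D(H^V)$ if and only if it lies in $H^2$. By Lemma \ref{domain}(i), such a function satisfies
\begin{equation}\label{free}
H^V\Psi=H_0\Psi=H_a\Psi .
\end{equation}
Third, differentiating $\|\min(|x|,n)\,e^{-itH^V}\Psi\|^2$ and letting $n\to\infty$ gives
\begin{equation}\label{moment}
\||x|\,e^{-itH^V}\Psi\|\le\||x|\Psi\|+2|t|\,\fq_V(\Psi)^{1/2}.
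\end{equation}

The scattering length $a\in(0,\ell]$ of $V$ is defined as in \cite[Appendix A]{LY}. With $\fa=a/\sqrt2$ and any $R>\ell$,
\begin{equation}\label{scat}
\inf\Big\{\int_{|y|<R}\big(|\nabla f|^2+V(\sqrt2y)|f|^2\big)dy:\ f=1\text{ on }|y|=R\Big\}=\frac{2\pi}{\log(R/\fa)} .
\end{equation}
The minimizer is radial, takes values in $[0,1]$, and equals $\log(|y|/\fa)/\log(R/\fa)$ for $\ell\le|y|\le R$. For hard discs of diameter $\ell$ one has $a=\ell$.

\section{The cubic NLS equation}\label{s-nls}

Let $g>0$ and $\varphi_0\in\mathcal S(\R^2)$. Equation \eqref{nls} has a unique global solution $\varphi\in C^\infty(\R;\mathcal S(\R^2))$, and $\|\varphi_t\|$ is conserved (see \cite[Chapter 3]{Tao}). The equation is pseudo-conformally invariant. For $t\ge1$ we can therefore write
\[
\varphi(t,x)=t^{-1}e^{i|x|^2/4t}\,\overline{\psi(1/t,x/t)},
\]
where $\psi$ solves the same equation and $\psi(1,\cdot)$ is a Schwartz function. Since $\psi$ is global, it belongs to $C^\infty([0,1];\mathcal S)$. Differentiating the formula, we find for all $j$ and all multi-indices $\alpha$
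\begin{equation}\label{decay}
\|\partial_t^j\partial_x^\alpha\varphi_t\|\le C,\qquad\|\partial_t^j\partial^\alpha_x\varphi_t\|_\infty\le\frac C{1+t}\qquad(t\ge0),
\end{equation}
with constants depending on $g,\varphi_0,j,\alpha$.

\section{Scale anomaly and non-concentration}\label{s-anomaly}

In this section $a>0$ is arbitrary and no constant depends on it. Consider the unitary dilation groups
\[
(U_s\Theta)(x)=e^{Ns}\Theta(e^sx),\qquad(U'_s\xi)_\sigma(z)=e^{(N-1)s}\xi_\sigma(e^sz).
\]
We write $U'_s=e^{isA}$, so that $iA\zeta={\rm div}_z(z\zeta)-(N-1)\zeta$ in each component.

\begin{prop}\label{virial}
Let $\Theta\in\D(H_a)$ have charge $\xi$. For all $R\ge2$ and $\zeta\in\D(A)$,
\[
|\la\xi,\zeta\ra|^2\le12\pi\,\|H_a\Theta\|\,\|\Theta\|\,\big(R\|\zeta\|^2+R^{-1}\|A\zeta\|^2\big).
\]
\end{prop}
\pf The definitions give
\[
\tau U_s=e^sU_s'\tau,\qquad U_sG^\lambda=G^{e^{2s}\lambda}\,e^sU_s',\qquad U_s'\Gamma_a^\lambda=\Gamma^{e^{2s}\lambda}_{e^{-s}a}U_s' .
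\]
Hence $U_s\Theta\in\D(H_{e^{-s}a})$, its charge is $e^sU'_s\xi$, and $H_{e^{-s}a}U_s\Theta=e^{2s}U_sH_a\Theta$. Formula \eqref{eq-green} with $\Theta'=U_s\Theta$ becomes
\begin{equation}\label{anomaly}
\frac s{2\pi}\,\la\xi,U_s'\xi\ra=e^{-s}\la H_a\Theta,U_s\Theta\ra-e^{s}\la\Theta,U_sH_a\Theta\ra .
\end{equation}
Multiply by $e^{-R|s|}/s$ and integrate over $|s|>\eta$. As $\eta\to0$, the left side tends to $\pi^{-1}\la\xi,R(R^2+A^2)^{-1}\xi\ra$. On the right side we meet the operators $\int_{|s|>\eta}e^{-R|s|\pm s}U_s\,ds/s$. By the spectral theorem their norms are at most
\[
\sup_{\alpha\in\R}\ 2\,\Big|\int_\eta^\infty e^{-Rs}\big(\pm\sinh s\,\cos\alpha s+i\cosh s\,\sin\alpha s\big)\frac{ds}s\Big|\le\log3+4<6 .
\]
For the first term we used $2\int_0^\infty e^{-2s}\sinh s\,ds/s=\log3$. For the second we used the second mean value theorem: $e^{-Rs}\cosh s$ decreases from $1$ to $0$, and the integral of $\sin s/s$ over any subinterval of $\R_+$ has modulus less than $2$. Therefore
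\[
\la\xi,R(R^2+A^2)^{-1}\xi\ra\le12\pi\,\|H_a\Theta\|\,\|\Theta\| ,
\]
and the Cauchy--Schwarz inequality concludes the proof.\cqfd

\begin{cor}\label{nonconc}
For $\Theta\in\D(H_a)$, $L\ge1$, $\rho>0$ and every pair $\sigma$,
\[
\big\|\one_{\{|x|\le L,\ |y_\sigma|\le\rho\}}\,\Theta\big\|\lesssim L^{1/2}\rho^{1/4}\,\|\Theta\|_{H_a}.
\]
\end{cor}
\pf We may assume $\rho\le1$. Let $F$ be a unit vector supported in the set in question, and put $w=(H_0+1)^{-1}F$ and $\zeta=\tau w$. Definition \ref{def-H} with $\lambda=1$ gives
\[
\la\Theta,F\ra=\la(H_a+1)\Theta,w\ra+\la\xi,\zeta\ra .
\]
By Lemma \ref{elem}(ii) and duality, $\|w\|_{H^{3/2}}=\|F\|_{H^{-1/2}}\le C\rho^{1/2}$. Lemma \ref{elem}(i) then yields $\|\zeta\|\lesssim\rho^{1/2}$.

Now fix a pair $\nu$, and let $z_k$ be the components of $z_\nu$. We have $(H_0+1)(z_kw)=z_kF-2\partial_{z_k}w$, so that $\sum_k\|z_kw\|_{H^2}^2\le CL^2$. By Lemma \ref{elem}(i) again,
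\[
\|{\rm div}_z(z\zeta_\nu)\|^2\le\sum_k\|z_k\zeta_\nu\|_{H^1}^2\le CL^2 .
\]
Hence $\|A\zeta\|\lesssim L$. Proposition \ref{virial} with $R=2L\rho^{-1/2}$ gives $|\la\xi,\zeta\ra|\lesssim L^{1/2}\rho^{1/4}\|\Theta\|_{H_a}$. Taking the supremum over $F$ finishes the proof.\cqfd

\section{Comparison with repulsive dynamics}\label{s-compare}

We can now state the central result of the paper.

\begin{thm}\label{main}
There are absolute constants $C,\delta>0$ with the following property. Let $N\ge2$, let $V$ be admissible with range $\ell$ and scattering length $a$, and let $M_V(\Psi)<\infty$. Then
\[
\sup_{t\in\R}\big\|e^{-itH_a}\Psi-e^{-itH^V}\Psi\big\|\le CN^C\ell^\delta M_V(\Psi).
\]
Moreover, there are $\Psi_\pm\in L^2(\R^{2N})$ such that $\limsup_{t\to\pm\infty}\|e^{-itH_a}\Psi-e^{-itH_0}\Psi_\pm\|$ obeys the same bound.
\end{thm}

The proof is prepared by three lemmas, in which $V$, $\ell$ and $a$ are as in the theorem and $\ell\le1/5$. The first one converts a single repulsive collision into a point collision. The error it makes is not small, but it is supported in a thin tube.

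\begin{lem}\label{transplant}
Let $L\ge1$, let $\sigma$ be a pair, and let $u\in\D(H^V)$ be supported in
$\{|x|\le L,\ |y_\nu|\ge10\ell\text{ for all }\nu\ne\sigma\}$.
There is $u'\in\D(H_a)$ such that $H_au'-H^Vu$ is supported in $\{|x|\le2L,\ |y_\sigma|\le4\ell\}$ and
\[
\|u'-u\|\lesssim\ell^{7/8}\|u\|_{H^V},\qquad\|H_au'-H^Vu\|\lesssim\ell^{-1/8}\|u\|_{H^V}.
\]
\end{lem}
\pf Write $y=y_\sigma$, $z=z_\sigma$, and let $h=-\Delta_y+V(\sqrt2y)$, defined by its form.

\smallskip\noindent{\it Step 1: the two-body profile.} Let
\[
f_0(y)=\frac{\log(|y|/\fa)}{\log(4\ell/\fa)},\qquad\mathcal A=\{y\in\R^2:\ 2\ell\le|y|\le4\ell\}.
\]
Since $\fa\le\ell$, we have $1/2\le f_0\le1$ on $\mathcal A$, $|\nabla f_0|\le1/|y|$, and $\|f_0\|_{L^2(|y|\le4\ell)}\le C\ell$. For $v\in H^1(\R^2)$ let $\mathfrak c(v)$ be the mean value of $v/f_0$ over $\mathcal A$. Lemma \ref{elem}(ii) gives
\begin{equation}\label{c-bound}
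|\mathfrak c(v)|\le C\ell^{-1/8}\|v\|_{H^1}.
\end{equation}
We claim that for $v\in\D(h)$
\begin{equation}\label{profile}
\|\nabla(v-\mathfrak c(v)f_0)\|_{L^2(\mathcal A)}+\ell^{-1}\|v-\mathfrak c(v)f_0\|_{L^2(\mathcal A)}\le C\ell^{7/8}\|v\|_h .
\end{equation}
As $h$ commutes with rotations, the radial part of $v$ and the remainder can be treated separately. The functional $\mathfrak c$ vanishes on the remainder, for which \eqref{profile} follows from Lemma \ref{agmon}.

Let then $v$ be radial, and let $f$ be the minimizer in \eqref{scat} for $R=4\ell$. Thus $0\le f\le1$, and $f=f_0$ on $\mathcal A$. Take a radial Lipschitz function $\phi$ equal to $1$ for $|y|\le2\ell$ and to $0$ for $|y|\ge4\ell$. Test $hv$ against $\phi f$, test the Euler--Lagrange equation of $f$ against $\phi v$, and subtract. This gives $\int\nabla\phi\cdot(f\nabla v-v\nabla f)=\int\phi f\,hv$. Letting $\phi$ approach the indicator function of a disc, we obtain
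\[
2\pi r\,f_0(r)^2\,(v/f_0)'(r)=-\int_{|y|<r}f\,hv\,dy\qquad\text{for a.e. }r\in[2\ell,4\ell].
\]
Hence $|(v/f_0)'|\le C\|hv\|$ and $|v/f_0-\mathfrak c(v)|\le C\ell\|hv\|$ on $\mathcal A$. The left side of \eqref{profile} is therefore at most $C\ell\|hv\|$, and the claim is proved.

\smallskip\noindent{\it Step 2: construction of $u'$.} The other pair potentials vanish near the support of $u$. So $u$ lies in the domain of $h-\Delta_z$, and $(h-\Delta_z)u=H^Vu$. The operators $h$ and $-\Delta_z$ are nonnegative and commute, whence
\[
\|hu\|+\|\nabla u\|+\|\nabla_y\nabla_zu\|\le C\|u\|_{H^V}.
\]
Let $c(z)=\mathfrak c(u(\cdot,z))$, and let $c_\ell=J_\ell c$ be its mollification from Lemma \ref{elem}(iii). By \eqref{c-bound}, $\|c\|_{H^1}\le C\ell^{-1/8}\|u\|_{H^V}$. Consequently
\begin{equation}\label{cl}
\|c_\ell\|+\ell^{-1}\|c-c_\ell\|+\ell\,\|\Delta_zc_\ell\|\lesssim\ell^{-1/8}\|u\|_{H^V}.
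\end{equation}
With $\vartheta(y)=\theta(|y|/2\ell)$ we define
\[
u'=(1-\vartheta)u+\vartheta f_0\,c_\ell .
\]
The first term falls under \eqref{free}. The second is supported within distance $9\ell$ of the support of $u$, hence away from $\pi_\nu$ for $\nu\neq\sigma$, and Lemma \ref{domain}(ii) applies to it. So $u'\in\D(H_a)$. Since $f_0$ is harmonic outside the origin, \eqref{leibniz} gives
\[
H_au'-H^Vu=-\vartheta H^Vu+2\nabla\vartheta\cdot\nabla_y(u-f_0c_\ell)+(\Delta\vartheta)(u-f_0c_\ell)-\vartheta f_0\,\Delta_zc_\ell .
\]
This function has the stated support. In the two middle terms we write $u-f_0c_\ell=(u-f_0c)+f_0(c-c_\ell)$, and we apply \eqref{profile} for each $z$ to the first part. The total norm is at most
\[
\|H^Vu\|+C\ell^{-1/8}\|u\|_{H^V}+C\ell^{-1}\|c-c_\ell\|+C\ell\,\|\Delta_zc_\ell\|\lesssim\ell^{-1/8}\|u\|_{H^V}
\]
by \eqref{cl}. Finally, $\|u'-u\|\le\|\vartheta u\|+C\ell\|c_\ell\|\lesssim\ell^{7/8}\|u\|_{H^V}$ by Lemma \ref{elem}(ii).\cqfd

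For $\Theta\in\D(H_a)$ and $\Psi\in\D(H^V)$ we set
\[
\W(\Theta,\Psi)=\la H_a\Theta,\Psi\ra-\la\Theta,H^V\Psi\ra,\qquad[\Psi]=\|(1+|x|)\Psi\|+\|(1+|x|)H^V\Psi\| .
\]

\begin{lem}\label{wronskian}
We have $|\W(\Theta,\Psi)|\lesssim\ell^{1/204}\,\|\Theta\|_{H_a}\,[\Psi]$.
\end{lem}
\pf Normalize $\|\Theta\|_{H_a}=1$. Suppose first that $\Psi$ is supported in $\{|x|\le L\}$ with $L\ge1$, and that $\|\Psi\|_{H^V}=1$. Let $\rho=\ell^{1/17}$, so that $\rho\ge2\ell$, and let
\[
\chi=\prod_{\{\sigma,\nu\},\ \sigma\ne\nu}\Big(1-\theta\big(r_{\sigma\nu}/20\rho\big)\Big).
\]
We decompose $\Psi=\Psi_1+u_0+\sum_\sigma u_\sigma$, where
\[
\Psi_1=(1-\chi)\Psi,\qquad u_\sigma=\theta(|y_\sigma|/\rho)\,\chi\Psi,\qquad u_0=\chi\Psi-\sum_\sigma u_\sigma .
\]
By \eqref{geom}, at each point of the support of $\chi$ at most one pair has $|y_\sigma|<10\rho$. Hence $u_0$ vanishes on all the tubes $\{|y_\sigma|<\rho\}$, and $\W(\Theta,u_0)=0$ by \eqref{free}.

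The functions $\Psi_1$ and $H^V\Psi_1$ are supported in the union of the sets $\{|x|\le L,\ r_{\sigma\nu}\le40\rho\}$. We have $|\nabla\chi|\lesssim\rho^{-1}$ and $|\Delta\chi|\lesssim\rho^{-2}$, so \eqref{leibniz} and Lemma \ref{agmon} give
\[
\|\Psi_1\|\lesssim\rho^{15/8},\qquad\|H^V\Psi_1\|\lesssim\rho^{-1/8}.
\]
Since $|y_\sigma|\le r_{\sigma\nu}$, Corollary \ref{nonconc} yields
\[
|\W(\Theta,\Psi_1)|\lesssim\rho^{15/8}+L^{1/2}\rho^{1/4}\rho^{-1/8}\lesssim L^{1/2}\rho^{1/8}.
\]

Each $u_\sigma$ satisfies the hypothesis of Lemma \ref{transplant}, and $\|u_\sigma\|_{H^V}\lesssim\rho^{-2}$ by \eqref{leibniz}. As $H_a$ is symmetric,
\[
\W(\Theta,u_\sigma)=\la H_a\Theta,u_\sigma-u'_\sigma\ra+\la\Theta,H_au_\sigma'-H^Vu_\sigma\ra .
\]
Using Corollary \ref{nonconc} once more, we get
\[
|\W(\Theta,u_\sigma)|\lesssim\big(\ell^{7/8}+L^{1/2}\ell^{1/4}\ell^{-1/8}\big)\rho^{-2}\lesssim L^{1/2}\ell^{1/8}\rho^{-2}.
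\]
With our choice of $\rho$, the three contributions add up to $|\W(\Theta,\Psi)|\lesssim L^{1/2}\ell^{1/136}$.

For a general $\Psi$, let $\chi_L=\theta(2|x|/L)$. By \eqref{leibniz}, $\|\chi_L\Psi\|_{H^V}\lesssim[\Psi]$ and $\|(1-\chi_L)\Psi\|_{H^V}\lesssim L^{-1}[\Psi]$. Therefore
\[
|\W(\Theta,\Psi)|\lesssim\big(L^{1/2}\ell^{1/136}+L^{-1}\big)[\Psi],
\]
and we take $L=\ell^{-1/204}$.\cqfd

\begin{lem}\label{finite}
With $\delta_0=1/1224$, we have for all $t\in\R$
\[
\big\|e^{-itH_a}\Psi-e^{-itH^V}\Psi\big\|\lesssim\ell^{\delta_0}(1+|t|)^2M_V(\Psi).
\]
\end{lem}
\pf Let $\varepsilon=CN^C\ell^{1/204}$ be the constant of Lemma \ref{wronskian}. We may assume that $\varepsilon\le1$ and $M_V(\Psi)=1$. Put $\Psi_t=e^{-itH^V}\Psi$. Choose $j\in C_c^\infty((-1,1))$ with integral $1$, and for $0<\eta\le1$ let
\[
\Psi^\eta_t=\int j(s)\,\Psi_{t+\eta s}\,ds .
\]
This is again a solution of the repulsive Schr\"odinger equation, and $H^V\Psi_t^\eta=-i\eta^{-1}\int j'(s)\Psi_{t+\eta s}\,ds$. The spectral theorem and \eqref{moment} give
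\[
\|\Psi_t^\eta-\Psi_t\|\le C\eta^{1/2},\qquad[\Psi_t^\eta]\le C\eta^{-1}(1+|t|).
\]
Let $P$ be the spectral projection of $H_a$ on $[-\varepsilon^{-1/2},\varepsilon^{-1/2}]$.

If $\Theta=P\Theta$ is a unit vector and $\Theta_t=e^{-itH_a}\Theta$, then $\|\Theta_t\|_{H_a}\le2\varepsilon^{-1/2}$ and $\partial_t\la\Theta_t,\Psi^\eta_t\ra=i\W(\Theta_t,\Psi_t^\eta)$. Integrating in time, we obtain
\[
\big\|P\big(\Psi_t^\eta-e^{-itH_a}\Psi_0^\eta\big)\big\|\le C\varepsilon^{1/2}\eta^{-1}(1+|t|)^2 .
\]
If instead $\Theta'$ is a unit vector with $P\Theta'=0$, we write $\Theta'=H_a\Theta$ with $\|\Theta\|\le\varepsilon^{1/2}$. Then $\la\Theta',\Psi_t^\eta\ra=\la\Theta,H^V\Psi_t^\eta\ra+\W(\Theta,\Psi^\eta_t)$, so that
\[
\|(1-P)\Psi^\eta_t\|\le(\varepsilon^{1/2}+2\varepsilon)[\Psi_t^\eta]\le C\varepsilon^{1/2}\eta^{-1}(1+|t|).
\]
We use this bound at times $0$ and $t$. Altogether,
\[
\|\Psi_t-e^{-itH_a}\Psi\|\le C\eta^{1/2}+C\varepsilon^{1/2}\eta^{-1}(1+|t|)^2 ,
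\]
and the choice $\eta=\varepsilon^{1/3}$ proves the lemma.\cqfd

\noindent{\bf Proof of Theorem \ref{main}.}
The statement is trivial for $\ell>1/20$, so let $\ell\le1/20$. By complex conjugation we may take $t\ge0$, and we normalize $M_V(\Psi)=1$. Let $T=\ell^{-\delta_0/4}$. For $t\le T$, Lemma \ref{finite} gives the bound with $\ell^{\delta_0/2}$. It remains to treat $t\geq T$. We show that at time $T$ the particles are already far apart and moving away from each other.

By Lemma \ref{model}(i) there is a model potential $V_*=V_{\mu,4\ell}$, with $\mu\le\mu_0$, whose scattering length is $a$. By Lemma \ref{model}(ii),
\[
M_*:=M_{V_*}(\Psi)\lesssim\ell^{-\delta_0/100}.
\]
Let $\Psi_*=e^{-iTH^{V_*}}\Psi$, and let $H$ denote either $H_a$ or $H^V$. Lemma \ref{finite}, applied to $V$ and to $V_*$, gives
\begin{equation}\label{atT}
\|e^{-iTH}\Psi-\Psi_*\|\lesssim\ell^{\delta_0/2}\,\ell^{-\delta_0/100}.
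\end{equation}

Consider the unitary operators $(\U_tF)(x)=(2it)^{-N}e^{i|x|^2/4t}F(x/2t)$. They satisfy
\[
(x+2it\nabla)\,\U_tF=i\,\U_t\nabla F,\qquad(i\partial_t+\Delta)\,\U_tF=\frac1{4t^2}\,\U_t\Delta F .
\]
Write $\Psi_*=\U_TF$. Lemma \ref{model}(iii) shows that $\|F\|_{H^1}\le CT^{1/8}M_*$. With $v=T^{-2/5}$ and a large $L$, define
\[
F_v=\theta(|x|/L)\prod_\sigma\big(1-\theta(|y_\sigma|/v)\big)\,J_vF .
\]
For $L$ large enough, Lemma \ref{elem}(ii)--(iii) gives
\[
\|F-F_v\|\lesssim v^{1/2}\|F\|_{H^1},\qquad\|\Delta F_v\|\lesssim v^{-2}\|F\|_{H^1}.
\]
For $t\ge T$ the function $\U_tF_v$ is in $H^2$ and vanishes wherever some $|y_\sigma|<2tv$. Since $2tv\ge2$, \eqref{free} shows that $H$ acts on it as $H_0$. Duhamel's formula gives
\[
\big\|e^{-i(t-T)H}\U_TF_v-\U_tF_v\big\|\le\frac{\|\Delta F_v\|}{4T}\qquad(t\ge T).
\]
Combining this with \eqref{atT}, and noting that $v^{1/2}=v^{-2}T^{-1}=T^{-1/5}$, we find for all $t\ge T$
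\[
\|e^{-itH}\Psi-\U_tF_v\|\lesssim\big(\ell^{\delta_0/2}+T^{1/8-1/5}\big)\ell^{-\delta_0/100}\lesssim\ell^{\delta_0/200}.
\]
The function $F_v$ is the same for both choices of $H$. This proves the first assertion with $\delta=\delta_0/200$. For the second, let $\Psi_+$ be the inverse Fourier transform of $F_v$, and recall that $\|e^{-itH_0}\Psi_+-\U_tF_v\|\to0$ as $t\to\infty$.\cqfd

The following consequence involves the point interaction alone. It bounds the probability that any bound cluster is present as $t\to\pm\infty$.

\begin{cor}\label{norecomb}
Let $0<a\le1$ and $\Psi\in H^1(\R^{2N})$ with $|x|\Psi\in L^2$. There are $\Psi_\pm\in L^2(\R^{2N})$ such that
\[
\limsup_{t\to\pm\infty}\big\|e^{-itH_a}\Psi-e^{-itH_0}\Psi_\pm\big\|\le CN^Ca^{\delta/2}\big(\|\Psi\|_{H^1}+\||x|\Psi\|\big).
\]
\end{cor}
\pf We may assume $a\le1/4$. Apply Theorem \ref{main} to a model potential $V_{\mu,4a}$ with $\mu\le\mu_0$ and scattering length $a$. Then estimate $M_V(\Psi)$ by Lemma \ref{model}(ii) with $\kappa=\delta$.\cqfd

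\section{Propagation of chaos}\label{s-chaos}

Theorem \ref{main} allows us to replace the point interaction by a weak repulsive potential of polynomially small range. For such a potential the energy method works again. In this section constants may depend on $g$ and $\varphi_0$, but not on $N$, $k$ or $t$.

\begin{thm}\label{thm-chaos}
Let $g>0$, $a_N=e^{-4\pi N/g}$, and $\varphi_0\in\mathcal S(\R^2)$ with $\|\varphi_0\|=1$. Let $\varphi_t$ solve \eqref{nls}, and let $\gamma_{k,N}^t$ be the $k$-particle reduced density matrix of $e^{-itH_{a_N}}\varphi_0^{\otimes N}$. There are $c,C>0$ such that, for $N\ge2$ and $1\le k\le N$,
\[
\sup_{t\in\R}\ {\rm Tr}\,\Big|\gamma_{k,N}^t-|\varphi_t^{\otimes k}\ra\la\varphi_t^{\otimes k}|\Big|\le C\sqrt k\,N^{-c}.
\]
\end{thm}
\pf We may assume that $N$ is large and $t\ge0$.

\smallskip\noindent{\it Step 1: change of interaction.} Let $\ell=N^{-\beta}$, where $\beta\ge1$ is an absolute constant fixed below. By Lemma \ref{model}(i) there is $\mu_N$ such that $V=V_{\mu_N,\ell}$ has scattering length $a_N$, and
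\[
\frac{4\pi}{\mu_N}=\frac{4\pi N}g-\beta\log N+O(1).
\]
Put $v=NV$. With Lemma \ref{model}(ii) we get, for some $q\in(1,8/7)$,
\begin{equation}\label{v}
\Big|\int v-g\Big|\le C\frac{\log N}N,\qquad\|v\|_q\le CN^{1/8}.
\end{equation}
Moreover $M_V(\varphi_0^{\otimes N})\le C\sqrt N$. Let $\Psi_t=e^{-itH^V}\varphi_0^{\otimes N}$. By Theorem \ref{main} we can fix $\beta$ so large that
\begin{equation}\label{replace}
\sup_t\|e^{-itH_{a_N}}\varphi_0^{\otimes N}-\Psi_t\|\le C/N .
\end{equation}
Let $p_t=|\varphi_t\ra\la\varphi_t|$, and let $p_{t,1}$ be this projection acting on the first particle. Following Pickl \cite{Pi}, we estimate
\[
\alpha(t)=1-\la\Psi_t,p_{t,1}\Psi_t\ra .
\]
The $k$-particle density matrix of $\Psi_t$ has expectation at least $1-k\alpha(t)$ in $\varphi_t^{\otimes k}$. Its trace distance to $p_t^{\otimes k}$ is therefore at most $2\sqrt{k\alpha(t)}$. In view of \eqref{replace}, it suffices to prove that $\sup_t\alpha(t)\le CN^{-2c}$ for some $c\in(0,1)$.

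\smallskip\noindent{\it Step 2: a bound that grows polynomially in time.} We claim that
\begin{equation}\label{poly}
\alpha(t)\le C(1+t)^{C_1}N^{-1/4}
\end{equation}
for some constant $C_1$. The argument uses coherent states as in \cite{GiVe1,RoSch,AB}, and an energy estimate for the fluctuations of the type used in \cite{BOS,NN}.

It is enough to prove \eqref{poly} for the smooth approximations of $V$ introduced in the proof of Lemma \ref{model}(iii). They satisfy \eqref{v} once the regularization parameter is small, and their dynamics converge strongly. So we assume $v\in C_c^\infty$, and we use only \eqref{v}, $v\ge0$ and the range of $v$. All the vectors below then lie in the domains of the products of powers of $\N$ and $d\Gamma(-\Delta)$, which justifies the differentiations. Put
\[
\mathcal T=d\Gamma(-\Delta),\qquad\mathcal V=\frac1{2N}\iint v(x-y)\,b_x^*b_y^*b_yb_x\,dx\,dy,
\]
\[
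\Xi_t=W(\sqrt N\varphi_t)^*\,e^{-it(\mathcal T+\mathcal V)}\,W(\sqrt N\varphi_0)\Omega .
\]
Up to a phase, $\Xi_t$ solves $i\partial_t\Xi=(\mathcal T+\mathcal V+\mathcal R(t))\Xi$, where
\begin{align*}
\mathcal R(t)={}&\int(v*|\varphi_t|^2)(x)\,b_x^*b_x\,dx+\iint v(x-y)\varphi_t(x)\overline{\varphi_t(y)}\,b_x^*b_y\,dx\,dy\\
&+\Big[\sqrt N\,b^*(r_t)+\frac12\iint K_t(x,y)\,b_x^*b_y^*\,dx\,dy\\
&\qquad+\frac1{\sqrt N}\iint v(x-y)\varphi_t(y)\,b_x^*b_y^*b_x\,dx\,dy+{\rm h.c.}\Big],
\end{align*}
with $r_t=(v*|\varphi_t|^2-g|\varphi_t|^2)\varphi_t$ and $K_t(x,y)=v(x-y)\varphi_t(x)\varphi_t(y)$.

Write $\la\cdot\ra$ for the expectation in $\Xi_t$, and set $n=\la\N\ra$, $e=\la\mathcal T+\mathcal V+\N\ra$ and $m=(1+t)^{-1}$. We estimate the terms of $\mathcal R$ by means of \eqref{decay} and \eqref{v}.
\begin{itemize}
\item The two terms in the first line are bounded by $Cm^2n$.
\item We have $\|r_t\|\le C(|\int v-g|+\ell)m^2\le CN^{-1/2}m^2$. So the linear term is bounded by $Cm^2n^{1/2}$.
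\item Since $v\ge0$, the Cauchy--Schwarz inequality bounds the cubic term by $Cm\la\mathcal V\ra^{1/2}n^{1/2}$.
\item For the pairing term, let $S=(1-\Delta)^{1/2}$ and $B=K_tS^{-1}$, and let $(f_j)$ be a real orthonormal basis of Schwartz functions. Then $\iint\overline{K_t}\,b_xb_y=\sum_jb(Bf_j)\,b(Sf_j)$. The modulus of its expectation is at most
\[
\Big(\sum_j\|b^*(Bf_j)\Xi_t\|^2\Big)^{1/2}\Big(\sum_j\|b(Sf_j)\Xi_t\|^2\Big)^{1/2}\le\big(\|B\|^2n+\|B\|_{\rm HS}^2\big)^{1/2}e^{1/2}.
\]
Here $\|B\|\le\|v\|_1\|\varphi_t\|_\infty^2\le Cm^2$. Since $L^q(\R^2)\subset H^{-1}(\R^2)$, we also have
\[
\|B\|_{\rm HS}^2=\int\|K_t(x,\cdot)\|_{H^{-1}}^2\,dx\le C\|\varphi_t\|_\infty^2\|v\|_q^2\le Cm^2N^{1/4}.
\]
\end{itemize}
By \eqref{decay}, the same bounds hold when one factor $\varphi_t$ is replaced by $\partial_t\varphi_t$. Commuting with $\N$ only multiplies each term by an integer of modulus at most two. Hence
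\[
|\la\mathcal R\ra|+|\la\partial_t\mathcal R\ra|+|\la[\mathcal R,\N]\ra|\le Cm\,(n+N^{1/4})^{1/2}(e+1)^{1/2}.
\]
For $C_0$ large, the quantity $Y=\la\mathcal T+\mathcal V+\mathcal R\ra+C_0(n+N^{1/4})$ therefore satisfies $Y\ge\frac12e+N^{1/4}$ and
\[
Y'=\la\partial_t\mathcal R\ra+C_0\la i[\mathcal R,\N]\ra\le CmY,\qquad Y(0)=C_0N^{1/4}.
\]
Gronwall's lemma gives $n\le C(1+t)^{C_1}N^{1/4}$.

The operator $d\Gamma(1-p_t)$ lies between $0$ and $\N$, and it commutes with $\N$ and with $W(\sqrt N\varphi_t)$. The $N$-particle component of $W(\sqrt N\varphi_t)\Xi_t$ is $d_N\Psi_t$. Thus $d_N^2N\alpha(t)\le n$, and \eqref{poly} follows from \eqref{dN}.

\smallskip\noindent{\it Step 3: large times.} We return to the potential $V$ itself and write $V_{12}=V(x_1-x_2)$. Since $\Psi_t\in C(\R;H^1)\cap C^1(\R;H^{-1})$, the function $\alpha$ is differentiable, and in the sense of forms
\[
\alpha'(t)=-i\big\la\Psi_t,\big[(N-1)V_{12}-g|\varphi_t(x_1)|^2,\,p_{t,1}\big]\Psi_t\big\ra .
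\]
Consequently
\[
|\alpha'(t)|\le2N\,\|V_{12}^{1/2}\Psi_t\|\,\|V_{12}^{1/2}p_{t,1}\Psi_t\|+2g\|\varphi_t\|_\infty^2 .
\]
Let $t\ge1$. Lemma \ref{model}(iii), the symmetry of $\Psi_t$ and $M_V(\varphi_0^{\otimes N})^2\le CN$ give $\|V_{12}^{1/2}\Psi_t\|^2\le CN^{-1}t^{-7/4}$. Also
\[
\|V_{12}^{1/2}p_{t,1}\Psi_t\|^2\le\|V\|_1\|\varphi_t\|_\infty^2\le CN^{-1}t^{-2}.
\]
Hence $|\alpha'(t)|\le Ct^{-15/8}$. Together with \eqref{poly}, this gives for every $T\ge1$
\[
\sup_{t\ge0}\alpha(t)\le CT^{C_1}N^{-1/4}+CT^{-7/8}.
\]
Taking $T=N^{1/(4C_1+4)}$ completes the proof.\cqfd

\begin{remark}\ \\
{\bf 1)} By \eqref{decay}, $e^{-it\Delta}\varphi_t$ has limits $\varphi_\pm$ in $L^2$ as $t\to\pm\infty$. The bound in Theorem \ref{thm-chaos} is uniform in time. So the asymptotic states $\Psi_\pm$ that Corollary \ref{norecomb} associates with $\varphi_0^{\otimes N}$ are, as $N\to\infty$, completely condensed in the NLS scattering states $\varphi_\pm$.\\
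{\bf 2)} Theorem \ref{main} also transfers finer information from regular potentials. For instance, let $w\geq0$ be nonzero, smooth, radial and compactly supported, let $\beta$ be large, and let $a$ be the scattering length of $(N-1)^{-1}N^{2\beta}w(N^\beta x)$. Then the Bogoliubov norm approximation of \cite[Theorem 1]{Rei} for product data holds for $H_a$ as well.
\end{remark}

\appendix
\begin{center}{\bf\Large Appendix}\end{center}

\section{Elementary estimates}

\begin{lem}\label{elem}
The following bounds hold with constants independent of $N$.\\
(i) $\|\tau_\sigma\Psi\|_{H^s}\le C\|\Psi\|_{H^{1+s}}$ for $s=1/2$ and $s=1$.\\
(ii) With $y=y_\sigma$, and likewise for functions of $y\in\R^2$ alone,
\[
\|\one_{\{|y|\le\rho\}}\Psi\|\le C\rho^{1/2}\|\Psi\|_{H^{1/2}},\qquad\|\one_{\{|y|\le\rho\}}\Psi\|\le C\rho^{7/8}\|\Psi\|_{H^1}.
\]
(iii) Let $J_\rho$ be the convolution on $\R^d$ with the probability density proportional to $(1-|x|/\rho)_+$. Then $J_\rho$ is a contraction on every $H^s$, and
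\[
\|F-J_\rho F\|\le\rho\|\nabla F\|,\qquad\|\Delta J_\rho F\|\le(d+1)\rho^{-1}\|\nabla F\| .
\]
\end{lem}
\pf For (i), apply the Cauchy--Schwarz inequality in the momentum $p\in\R^2$ normal to $\pi_\sigma$, and use $\int(1+k^2+p^2)^{-1-s}dp=\pi s^{-1}(1+k^2)^{-s}$. For (ii), combine H\"older's inequality in $y$ with the embeddings $H^{1/2}(\R^2)\subset L^4$ and $H^1(\R^2)\subset L^{16}$. In (iii) the density is supported in the ball of radius $\rho$, and its gradient has $L^1$ norm $(d+1)/\rho$.\cqfd

The next lemma uses Agmon's weighted identity \cite{Ag} with a power weight.

\begin{lem}\label{agmon}
Let $V$ be admissible. Consider one of the following two situations:\\
(a) $K=H^V$, $r=r_{\sigma\nu}$, and $\Psi\in\D(K)$;\\
(b) $K=-\Delta_y+V(\sqrt2y)$ on $\R^2$, $r=|y|$, and $\Psi\in\D(K)$ has mean zero on every circle centered at the origin.\\
Then for all $\rho>0$
\[
\|\one_{\{r\le\rho\}}\nabla\Psi\|+\rho^{-1}\|\one_{\{r\le\rho\}}\Psi\|\le C\rho^{7/8}\|\Psi\|_K .
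\]
\end{lem}
\pf Let $\vartheta=\max(r,\rho)^{-7/8}$, a bounded Lipschitz function, and let $Z=\|\nabla(\vartheta\Psi)\|$. In both cases Hardy's inequality $\|r^{-1}\vartheta\Psi\|\le Z$ holds. In case (a) this is because the codimension is four, and in case (b) because the angular momentum is at least one. We have $|\nabla\vartheta|\le\frac78\,\vartheta/r$ and $\vartheta^2\le\vartheta/r+1$. Since the potential is nonnegative,
\[
Z^2\le{\rm Re}\la\vartheta^2\Psi,K\Psi\ra+\||\nabla\vartheta|\Psi\|^2\le(Z+\|\Psi\|)\|K\Psi\|+\tfrac{49}{64}Z^2 .
\]
Thus $Z\le C\|\Psi\|_K$. It remains to observe that $\vartheta=\rho^{-7/8}$ on $\{r\le\rho\}$ and to apply Hardy's inequality again.\cqfd

\section{A family of model potentials}

Let $w_*(x)=c_0|x|^{-7/4}\theta(2|x|)$ on $\R^2$, with $c_0$ chosen so that $\int w_*=1$. For $\mu>0$ and $0<\ell\le1$, the potential
\[
V_{\mu,\ell}(x)=\mu\,\ell^{-2}w_*(x/\ell)
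\]
is admissible with range $\ell$. The singularity at the origin is chosen so that $2w_*+x\cdot\nabla w_*\le w_*/4$.

\begin{lem}\label{model}
Let $V=V_{\mu,\ell}$.\\
(i) The scattering length of $V$ is $\ell\,s(\mu)$, where $s$ is positive, continuous and nondecreasing. We have $s(\mu_0)\ge1/4$ for some $\mu_0$, and $\log(1/s(\mu))=4\pi/\mu+O(1)$ as $\mu\to0$.\\
(ii) For every $\kappa>0$ there is $q\in(1,8/7)$ such that $\|V\|_q\le C_\kappa\mu\,\ell^{-\kappa}$. Moreover,
\[
\fq_V(\Psi)\le C_\kappa N^2(1+\mu\,\ell^{-\kappa})\|\Psi\|_{H^1}^2 .
\]
(iii) If $\Psi_t=e^{-itH^V}\Psi$ and $t\ge1$, then, with an absolute constant $C$,
\[
\|(x+2it\nabla)\Psi_t\|^2+4t^2\sum_{i<j}\la\Psi_t,V(x_i-x_j)\Psi_t\ra\le Ct^{1/4}M_V(\Psi)^2 .
\]
\end{lem}
\pf (i) By scaling we may take $\ell=1$. Let $E(\mu)=2\pi/\log(2\sqrt2/s(\mu))$ be the infimum \eqref{scat} for $R=2$. It is concave and nondecreasing in $\mu$, hence continuous. As $\mu\to\infty$, any weak limit of minimizers vanishes where $w_*(\sqrt2y)>0$. Thus $\lim s(\mu)\ge1/2$.

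The trial function $f=1$ gives $E(\mu)\le\mu/2$. Conversely, write $f=1-u$ with $u$ real and zero on the boundary. Since $w_*\in H^{-1}(\R^2)$, the functional in \eqref{scat} is at least
\[
\|\nabla u\|^2+\frac\mu2-2\mu\int w_*(\sqrt2y)\,u\,dy\ge\frac\mu2-C\mu^2 .
\]
These two bounds give the asymptotics of $s$.

(ii) We have $\|V\|_q=\mu\,\ell^{-2(1-1/q)}\|w_*\|_q$, which is finite for $q<8/7$. Take $q$ close to $1$. The bound on the form follows from H\"older's inequality and the embedding $H^1(\R^2)\subset L^{2q/(q-1)}$.

(iii) Let $V^\eta$ be defined like $V$, with $|x|^{-7/4}$ replaced by $(|x|^2+\eta^2)^{-7/8}$ in $w_*$. These potentials are smooth, and they increase to $V$ and converge to it in $L^q$ as $\eta\to0$. The corresponding dynamics $\Psi_t^\eta$ therefore converge strongly to $\Psi_t$, and they are bounded in $H^1$ uniformly in $t$ and $\eta$.

Let $Q_\eta(t)$ be the left side of (iii) for $V^\eta$ and $\Psi^\eta_t$. The pseudo-conformal identity (compare \cite{GiVe2}) reads
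\[
Q_\eta'(t)=4t\sum_{i<j}\big\la\Psi_t^\eta,(2V^\eta+x\cdot\nabla V^\eta)(x_i-x_j)\,\Psi_t^\eta\big\ra .
\]
A direct computation gives
\[
2V^\eta+x\cdot\nabla V^\eta\le\frac14V^\eta+\frac74\,\frac{\eta^2}{|x/\ell|^2+\eta^2}\,V ,
\]
and the last term tends to zero in $L^q$ by dominated convergence. Hence $Q_\eta'\le Q_\eta/(4t)+o(1)$, uniformly on bounded intervals of $t\ge1$. By \eqref{moment} and conservation of energy, $Q_\eta(1)\le CM_V(\Psi)^2$. Integrating, we obtain $\limsup_{\eta\to0}Q_\eta(t)\le Ct^{1/4}M_V(\Psi)^2$. The claim follows by weak lower semicontinuity of the first term and Fatou's lemma for the second.\cqfd

\begin{thebibliography}{GiVe2}

\bibitem[ABGT]{ABGT} R.~Adami, C.~Bardos, F.~Golse, A.~Teta. Towards a rigorous derivation of the cubic NLSE in dimension one. Asymptot. Anal. 40 (2004), 93--108.

\bibitem[AGT]{AGT} R.~Adami, F.~Golse, A.~Teta. Rigorous derivation of the cubic NLS in dimension one. J. Stat. Phys. 127 (2007), 1193--1220.

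\bibitem[Ag]{Ag} S.~Agmon. Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations. Princeton University Press, 1982.

\bibitem[AB]{AB} Z.~Ammari, S.~Breteaux. Propagation of chaos for many-boson systems in one dimension with a point pair-interaction. Asymptot. Anal. 76 (2012), 123--170.

\bibitem[BOS]{BOS} N.~Benedikter, G.~de Oliveira, B.~Schlein. Quantitative derivation of the Gross--Pitaevskii equation. Comm. Pure Appl. Math. 68 (2015), 1399--1482.

\bibitem[BDN]{BDN} L.~Bo{\ss}mann, C.~Dietze, P.~T.~Nam. Focusing dynamics of 2D Bose gases in the instability regime. arXiv preprint (2023).

\bibitem[DDLO]{DDLO} W.~S.~Daza, J.~E.~Drut, C.~L.~Lin, C.~R.~Ord\'o\~nez. Virial expansion for the Tan contact and Beth--Uhlenbeck formula from 2D SO(2,1) anomalies. arXiv:1801.08086.

\bibitem[DFT]{DFT} G.~F.~Dell'Antonio, R.~Figari, A.~Teta. Hamiltonians for systems of $N$ particles interacting through point interactions. Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994), 253--290.

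\bibitem[DR]{DR} J.~Dimock, S.~G.~Rajeev. Multi-particle Schr\"odinger operators with point interactions in the plane. J. Phys. A 37 (2004), 9157--9173.

\bibitem[FS]{FS} R.~L.~Frank, R.~Seiringer. Large particle number asymptotics for point-interacting bosons in the plane. arXiv:2611.06669.

\bibitem[GiVe1]{GiVe1} J.~Ginibre, G.~Velo. The classical field limit of scattering theory for nonrelativistic many-boson systems I, II. Comm. Math. Phys. 66 (1979), 37--76, and 68 (1979), 45--68.

\bibitem[GiVe2]{GiVe2} J.~Ginibre, G.~Velo. On a class of nonlinear Schr\"odinger equations II. Scattering theory, general case. J. Funct. Anal. 32 (1979), 33--71.

\bibitem[GH]{GH} M.~Griesemer, M.~Hofacker. From short-range to contact interactions in two-dimensional many-body quantum systems. arXiv:2103.06834.

\bibitem[GQT]{GQT} Y.~Gu, J.~Quastel, L.-C.~Tsai. Moments of the 2D SHE at criticality. Probab. Math. Phys. 2 (2021), 179--219.

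\bibitem[Hep]{Hep} K.~Hepp. The classical limit for quantum mechanical correlation functions. Comm. Math. Phys. 35 (1974), 265--277.

\bibitem[Hof]{Hof} J.~Hofmann. Quantum anomaly, universal relations, and breathing mode of a two-dimensional Fermi gas. Phys. Rev. Lett. 108 (2012), 185303.

\bibitem[JLP]{JLP} M.~Jeblick, N.~Leopold, P.~Pickl. Derivation of the time dependent Gross--Pitaevskii equation in two dimensions. Comm. Math. Phys. 372 (2019), 1--69.

\bibitem[KSS]{KSS} K.~Kirkpatrick, B.~Schlein, G.~Staffilani. Derivation of the two-dimensional nonlinear Schr\"odinger equation from many body quantum dynamics. Amer. J. Math. 133 (2011), 91--130.

\bibitem[Lav]{Lav} R.~Lavine. Commutators and scattering theory I. Repulsive interactions. Comm. Math. Phys. 20 (1971), 301--323.

\bibitem[LW]{LW} X.-M.~Li, T.-C.~Wang. Near-optimal bounds for the critical 2d SHF and the delta-Bose gas. arXiv:2611.03191.

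\bibitem[LY]{LY} E.~H.~Lieb, J.~Yngvason. The ground state energy of a dilute two-dimensional Bose gas. J. Stat. Phys. 103 (2001), 509--526.

\bibitem[NN]{NN} P.~T.~Nam, M.~Napi\'orkowski. Norm approximation for many-body quantum dynamics: focusing case in low dimensions. Adv. Math. 350 (2019), 547--587.

\bibitem[OPL]{OPL} M.~Olshanii, H.~Perrin, V.~Lorent. Example of a quantum anomaly in the physics of ultracold gases. Phys. Rev. Lett. 105 (2010), 095302.

\bibitem[Pi]{Pi} P.~Pickl. A simple derivation of mean field limits for quantum systems. Lett. Math. Phys. 97 (2011), 151--164.

\bibitem[Rei]{Rei} L.~Reichmann. Dynamics of two-dimensional Bose gases in the focusing case. arXiv:2610.33212.

\bibitem[RoSch]{RoSch} I.~Rodnianski, B.~Schlein. Quantum fluctuations and rate of convergence towards mean field dynamics. Comm. Math. Phys. 291 (2009), 31--61.

\bibitem[Ros]{Ros} M.~Rosenzweig. The mean-field limit of the Lieb--Liniger model. arXiv:1912.07585.

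\bibitem[Sof]{Sof} A.~Soffer. Monotonic local decay estimates. arXiv preprint (2011).

\bibitem[Tao]{Tao} T.~Tao. Nonlinear Dispersive Equations: Local and Global Analysis. CBMS Regional Conference Series in Mathematics 106, Amer. Math. Soc., 2006.

\end{thebibliography}
\end{document}
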